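# A coarse Hilbert–Smith theorem: Poincaré duality groups are graphically discrete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a totally disconnected locally compact group containing a Poincaré duality group as a lattice has a compact open normal subgroup. In particular, the fundamental group of any closed aspherical manifold has finite index in the automorphism group of each of its Cayley graphs. The proof combines the support-controlled coarse Alexander duality of Banerjee and Okun with Smith theory. It needs neither a curvature hypothesis nor a boundary at infinity.

## 1. Introduction

We write *tdlc* for totally disconnected locally compact. A topological group is *compact-by-discrete* if it has a compact open normal subgroup. Following Margolis, Shepherd, Stark and Woodhouse [MSSW], a finitely generated group Γ is *graphically discrete* if Aut(X) is compact-by-discrete whenever Γ acts properly and cocompactly on a connected locally finite graph X. Nonabelian free groups are not graphically discrete.

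We consider the following problem.

> Is the fundamental group of every closed aspherical manifold graphically discrete?

This is a large-scale analogue of the Hilbert–Smith conjecture, which says that a locally compact group acting faithfully on a connected manifold is a Lie group. In negative curvature there are two explicit conjectures.

* Hyperbolic groups with boundary S^k, k ≥ 4, are graphically discrete [MSSW, §1.5].
* If a closed negatively curved manifold is not homeomorphic to a locally symmetric one, its fundamental group has no nontrivial lattice embeddings [BFS, §1.3].

### Previous results

Among Poincaré duality groups, graphical discreteness was known for particular families, including:

* virtually nilpotent groups (Trofimov), irreducible lattices in semisimple Lie groups (Furman, Bader–Furman–Sauer), and certain solvable groups (Dymarz); see [MSSW, §1.2];
* closed aspherical 3-manifold groups [MSSW];
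* hyperbolic groups with boundary S^k for k ≤ 3 [MSSW], using Pardon's theorem [P];
* fundamental groups of closed n-manifolds, n ≥ 5, with curvature in [−(1+1/(n−1))², −1] [BFS, Theorem E].

Mj [Mj] excluded p-adic groups of quasi-isometries of a hyperbolic Poincaré duality group Γ when the conformal dimension of ∂Γ is less than dim ∂Γ + 2.

In October 2026, OpenAI announced a proof of the Hilbert–Smith conjecture for manifolds of every dimension; see the account in [X]. Granting it, the arguments of [MSSW] and [BFS] extend to sphere boundaries of all dimensions. That route needs a boundary which is a manifold and on which quasi-isometries act. No such boundary is available for a general aspherical manifold group. We do not use the announced result.

### New results

For a tdlc group G, let cd_ℚ G be the projective dimension of ℚ in the category of discrete ℚG-modules [CW].

**Theorem A.** *Let Γ be a finitely generated group of cohomological dimension n, with 1 ≤ n < ∞. Suppose the abelian group Hⁿ(Γ;ℤΓ) is finitely generated and infinite. For example, Γ may be any Poincaré duality group of dimension n.*

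1. *Every compactly generated tdlc group G that is quasi-isometric to Γ and has cd_ℚ G < ∞ is compact-by-discrete.*
2. *Every tdlc group containing Γ as a lattice is compact-by-discrete. In particular, Γ is graphically discrete.*
3. *Γ has finite index in the automorphism group of each of its locally finite Cayley graphs.*

This answers the problem in full. The next theorem allows torsion.

**Theorem B.** *Let Γ be a hyperbolic group with dim ∂Γ = n−1 ≥ 0. Suppose the reduced Čech cohomology group Ȟⁿ⁻¹(∂Γ;ℤ) is finitely generated and infinite. Then every compactly generated tdlc group quasi-isometric to Γ is compact-by-discrete. In particular, Γ is graphically discrete.*

This proves the conjecture of [MSSW] independently of the Hilbert–Smith conjecture. It also covers boundaries that are not manifolds, such as the Pontryagin sphere.

**Corollary C.** *Let M be a closed negatively curved Riemannian n-manifold. If π₁M has a nontrivial lattice embedding in the sense of [BFS], then M is homotopy equivalent to a locally symmetric manifold, and homeomorphic to one if n ≠ 4.*

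This is the conjecture of [BFS], except that in dimension 4 we obtain only a homotopy equivalence.

Section 6 shows that every positive rank of Hⁿ(Γ;ℤΓ) occurs in Theorem A. The examples give a negative answer to a question of Serre.

### Method

Banerjee and Okun [BO], building on Kapovich and Kleiner [KK], express coarse Poincaré duality through maps of Roe's complexes that control supports. Their key observation is that such maps restrict to subcomplexes defined by coarse support conditions. This gives Alexander duality and shows that a nontrivial top-dimensional cycle has coarsely dense support [BO, §6].

We apply this to the chains supported where an automorphism has small orbits. Suppose a pro-p automorphism fixes a large ball but moves some point very far. Smith theory then shows that, for each fixed m, the part of the orbit space with orbits of length at most p^m carries no top-dimensional homology mod p^m. On the other hand, averaging produces an invariant fundamental cycle with bounded denominators. Modulo p^m, its image in the orbit space is supported on those short orbits, which is a contradiction.

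The Smith theory follows the classical ideas of Newman, Smith and Floyd (see [Bre, Chapter III]). Hambleton and Savin [HS] developed a coarse Smith theory for finite groups, assuming finite asymptotic dimension. We avoid that assumption by adapting Serre's tensor power trick [Bro, VIII.3]. According to [X], the announced proof of Hilbert–Smith also plays bounded denominators against p-divisibility, for a signature invariant.

## 2. Coarse duality in the top degree

Let X be the vertex set of a connected graph of bounded degree, with its path metric and a base point x₀. Write B_ρ(A) for the closed ρ-neighbourhood of A.

A tdlc group acts *geometrically* on X if it acts by graph automorphisms, with compact open vertex stabilizers and finitely many orbits. Every compactly generated tdlc group has such an action, on a Cayley–Abels graph, and is quasi-isometric to that graph.

An *i-simplex* is a tuple σ ∈ X^{i+1}. Write |σ| for its set of vertices and diam σ for diam |σ|. Let C_*(X;R) be the complex of finite R-linear combinations of simplices, with the usual boundary ∂. It is a resolution of R. Coefficients are integral unless specified.

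Following Roe [R], we use two further complexes.

* A *coarse chain* is a possibly infinite combination of i-simplices of bounded diameter. It has *scale r* if these diameters are at most r.
* A *coarse cochain* is a function X^{i+1} → ℤ whose support contains only finitely many simplices of diameter ≤ r, for each r.

Coarse cochains form a complex CX^*(X). Its cohomology HX^*(X) is a quasi-isometry invariant. The pairing ψ(z) of a coarse cochain with a coarse chain is a finite sum. We write δ_σ for the indicator cochain of σ.

A linear map f: C_i(X;R) → C_j(X;R) is *controlled* if for every r there is ρ such that, whenever diam σ ≤ r, every simplex τ occurring in fσ satisfies |τ| ⊂ B_ρ(|σ|). A graded map is controlled if it is controlled in each degree. Controlled maps extend to coarse chains, and integral ones act on coarse cochains by precomposition. A map that is equivariant for a geometric action is controlled, since there are finitely many orbits of i-simplices of each diameter.

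Call a chain map *augmented* if it preserves the augmentation.

**Lemma 2.1.** *If f is a controlled augmented chain map of C_*(X;R) to itself, then 1 − f = ∂h + h∂ for a controlled h. The control of h depends only on that of f. If f is equivariant, so is h.*

*Proof.* Define inductively

hσ = v * (σ − fσ − h∂σ),

where v is the first vertex of σ, and v * prepends v to each simplex. By induction the expression in brackets is a reduced cycle, so it equals ∂hσ. Every vertex of hσ is a vertex of σ, or of fτ for a face τ of σ. The formula commutes with any symmetry of f. ∎

**Definition.** For n ≥ 1, call X a *coarse n-pseudomanifold* if:

* **(P1)** there is a controlled augmented chain map e: C_*(X) → C_*(X) that vanishes in all degrees greater than n;
* **(P2)** HXⁿ(X) is finitely generated and infinite.

Condition (P1) bounds the coarse cohomological dimension; compare [M]. It is a quasi-isometry invariant: given quasi-inverse quasi-isometries α: Y → X and β: X → Y, use β_* e α_* on Y. The map e plays the role of the composite of the two duality maps in [BO].

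Our main result is the following.

**Theorem 2.2 (coarse Hilbert–Smith theorem).** *If a tdlc group G acts geometrically on a coarse n-pseudomanifold X and cd_ℚ G < ∞, then G is compact-by-discrete.*

Until the end of Section 5.1, fix such G and X. Fix e, and let h be its homotopy from Lemma 2.1. Choose cocycles φ₁,…,φ_s whose classes generate HXⁿ(X). For a coarse n-chain z with coefficients in R, put φ(z) = (φ₁(z),…,φ_s(z)) ∈ R^s.

The next proposition is the part of coarse Alexander duality that we need.

**Proposition 2.3.**

(a) *Let z be a coarse i-cycle over a commutative ring R. If i > n, or if i = n and φ(z) = 0, then ez = 0. Hence z = ∂hz.*

(b) *For every r there is L(r) such that, if z is a coarse n-cycle of scale r with φ(z) ≠ 0, then every point of X is within L(r) of a simplex of z.*

(c) *There is an integral coarse n-cycle z with φ(z) ≠ 0.*

*Proof.* Since e∂ = ∂e = 0 on C_{n+1}, the cochain ψe is a cocycle for every ψ ∈ CXⁿ(X).

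(a) The case i > n is immediate. For i = n, the coefficient of σ in ez is (δ_σe)(z). The cocycle δ_σe is an integral combination of the φ_j plus a coboundary, so it vanishes on z.

(b) The simplices of diameter ≤ r in the supports of the φ_j lie in some ball B_ρ(x₀). For each g ∈ G, the translates gφ_j also generate HXⁿ(X), so they cannot all vanish on z. Thus z has a simplex in B_ρ(gx₀). The orbit Gx₀ is coarsely dense, which proves (b).

(c) We argue as in [BO, §9]. Specker's theorem [Sp] says that, for countable S, every homomorphism ℤ^S → ℤ is a finite linear combination of coordinates.

Choose a nonzero homomorphism λ: HXⁿ(X) → ℤ. Define Φ: CXⁿ(X) → ℤ by Φ(ψ) = λ[ψe], and put z(σ) = Φ(δ_σ). Let S be any set of n-simplices containing only finitely many of each diameter. Then ℤ^S ⊂ CXⁿ(X). By Specker's theorem, z is nonzero at only finitely many elements of S, and Φ(ψ) = ψ(z) on ℤ^S.

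As S is arbitrary, z has bounded scale and Φ(ψ) = ψ(z) for all ψ. Since Φ kills coboundaries, z is a cycle. Finally φ_j − φ_je = φ_jh∂ is a coboundary, so φ_j(z) = λ[φ_j]. This is nonzero for some j. ∎

## 3. An invariant integral cycle

Rational permutation modules with compact open stabilizers are projective discrete modules, by averaging over the stabilizers. So C_*(X;ℚ) is a projective resolution of ℚ. Consequently cd_ℚ G ≤ m if and only if:

> **(E_m)** There is a G-equivariant augmented chain map E of C_*(X;ℚ) to itself that vanishes in all degrees greater than m.

Indeed, if cd_ℚ G ≤ m, factor through a projective resolution of length m. Conversely, E is equivariantly homotopic to the identity, so Ext^i(ℚ,−) vanishes for i > m. This equivalence holds for any geometric action.

**Lemma 3.1.** *Condition (E_n) holds.*

*Proof.* We know (E_m) for some m. Suppose m > n. We deduce (E_{m−1}).

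On C_m we have 1 = ∂h + h∂, and on C_{m+1} we have E∂ = ∂E = 0. Hence E = u∂ on C_m, where u = Eh: C_{m−1} → C_m is controlled. It follows that (gug⁻¹)∂ = E on C_m for every g ∈ G.

Choose a representative σ of each G-orbit of m-simplices. For σ′ in the orbit of σ, define the coefficient of σ′ in u′τ to be the mean of the coefficient of σ′ in gug⁻¹τ over the compact coset {g : gσ = σ′}. That coefficient depends only on g⁻¹τ, which ranges over a finite G_σ-orbit. The mean is therefore rational.

All the maps gug⁻¹ have the same control, so u′τ is a finite chain. By construction u′ is G-equivariant, and u′∂ = E on C_m. Extend u′ by zero in the other degrees. Then E − u′∂ − ∂u′ satisfies (E_{m−1}). ∎

**Proposition 3.2.** *There are a compact open subgroup K ≤ G_{x₀} and a K-invariant integral coarse n-cycle c with φ(c) ≠ 0.*

*Proof.* Take z from Proposition 2.3(c), of scale r, and take E from (E_n). Let K be the pointwise stabilizer of x₀ and of the finitely many simplices of diameter ≤ r in the supports of the φ_j.

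For g ∈ K we have φ(gz) = φ(z). By Proposition 2.3(a), gz − z = ∂b for a coarse (n+1)-chain b. Thus

gEz − Ez = E∂b = ∂Eb = 0.

By Lemma 2.1, φ(Ez) = φ(z). There are finitely many G-orbits of n-simplices of diameter ≤ r. So there is an integer N ≥ 1 such that N·Eσ is integral for all such simplices σ. Put c = N·Ez. ∎

## 4. A coarse Newman theorem

**Theorem 4.1.** *For each prime p there is L with the following property. Let g be an automorphism of X that fixes c, fixes B_L(x₀) pointwise, and has all its orbits of finite p-power length. Then d(x,gx) ≤ L for every x ∈ X.*

The proof occupies this section. Suppose the theorem fails for p. For each k ≥ 1, choose a counterexample g_k for L = k.

### 4.1. Setup

We first enlarge X so that finite orbits give fixed points. Let W be the set of nonempty finite subsets of X, containing X as the singletons. For σ = (w₀,…,w_i) ∈ W^{i+1}, put |σ| = w₀ ∪ … ∪ w_i ⊂ X and diam σ = diam |σ|.

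Only finitely many i-simplices of diameter ≤ r meet a given finite subset of X. Hence the definitions of coarse chains, coarse cochains and controlled maps, and Lemma 2.1, apply verbatim to W.

Choose π: W → X with π(w) ∈ w. Extend e and φ to W as eπ_* and φπ_*, and define h on W by Lemma 2.1. Parts (a) and (b) of Proposition 2.3 remain true on W: apply them to π_*z.

Let 𝒞(R) be the complex of sequences z = (z_k) of coarse R-chains on W that have a common scale, modulo sequences that are eventually zero. Define an automorphism g of 𝒞(R) by gz = (g_kz_k). Termwise evaluation gives a map

φ: 𝒞_n(R) → (∏_k R^s)/(⊕_k R^s),

which kills boundaries. At each scale the φ_j are supported on finitely many simplices, and g_k fixes these for large k. Therefore

**(1)** φ(gz) = φ(z).

For a ≥ 0, let V_k^a ⊂ W be the fixed set of g_k^{p^a}. Define a retraction θ_k^a: W → V_k^a by

θ_k^a(w) = ⋃_{j∈ℤ} g_k^{jp^a} w.

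It commutes with g_k, and w ⊂ θ_k^a(w). Define g-invariant subcomplexes F^a ⊂ N^a of 𝒞(𝔽_p) as follows.

* F^a consists of the sequences for which all vertices of z_k lie in V_k^a.
* N^a consists of the sequences for which diam θ_k^a(σ) is bounded, as k varies and σ ranges over the simplices of z_k.

Thus F⁰ ⊂ F¹ ⊂ …. We need two properties of N^a.

**(2)** *A sequence of maps controlled uniformly in k sends chains in N^a to chains in N^a.*

Indeed, since g_k is an isometry, |τ| ⊂ B_ρ(|σ|) implies |θ_k^aτ| ⊂ B_ρ(|θ_k^aσ|).

**(3)** *The maps θ_k^a induce a g-equivariant chain retraction θ^a: N^a → F^a. It is equivariantly homotopic to the identity through the prism operator*

(w₀,…,w_i) ↦ Σ_j (−1)^j (w₀,…,w_j, θ_k^aw_j,…,θ_k^aw_i).

Every simplex τ produced from σ by either map satisfies |σ| ⊂ |τ| ⊂ |θ_k^aσ|. The first inclusion shows that the resulting sums are locally finite. The second shows that they lie in N^a.

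### 4.2. Duality for the fixed complexes

**Lemma 4.2.** *For every a ≥ 0, we have H_i(F^a) = 0 for i > n, and φ is injective on H_n(F^a). Moreover H_n(F⁰) = 0.*

*Proof.* Let z ∈ F^a be an i-cycle with i > n, or an n-cycle with φ(z) = 0. By Proposition 2.3(a), z = ∂hz. By (2), hz ∈ N^a. Hence z = θ^az = ∂θ^ahz bounds in F^a.

Now let z ∈ F⁰ be an n-cycle of scale r, and suppose φ(z_k) ≠ 0 for infinitely many k. For all large such k, Proposition 2.3(b) puts every x ∈ X within L(r) of a g_k-invariant set of diameter ≤ r. Thus d(x,g_kx) ≤ 2L(r) + r for all x. This is impossible for large k, since g_k moves some point by more than k. So φ(z) = 0, and z bounds. ∎

### 4.3. The free part has finite homological dimension

Fix a ≥ 1 and put q = p^a. The group Q = ℤ/q acts on V_k^a through g_k, and on F^a through g. Put D = F^a/F^{a−1}. A subscript Q denotes coinvariants.

**Lemma 4.3.** *D is a complex of free 𝔽_pQ-modules, and H_i(D_Q) = 0 for i > nq.*

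*Proof.* Every nontrivial subgroup of Q contains the subgroup of order p. So Q acts freely on U_k = V_k^a ∖ V_k^{a−1}. In each degree, F^{a−1} has a Q-invariant complement in F^a, consisting of the chains supported on simplices with a vertex in U_k. Choosing one simplex in each orbit shows that this complement is a free module. Hence D is degreewise free.

*Step 1: removing a neighbourhood of the fixed part.* Put I = F^a ∩ N^{a−1}. By the same argument, I/F^{a−1} is degreewise free. The prism operator for θ^{a−1} preserves I and F^{a−1}, so I/F^{a−1} is equivariantly contractible. Free 𝔽_pQ-modules are injective, so

0 → I/F^{a−1} → D → F^a/I → 0

splits equivariantly in each degree. It follows that

**(4)** H_*(D_Q) ≅ H_*((F^a/I)_Q).

Let F′ ⊂ F^a consist of the sequences for which all vertices of z_k lie in U_k. If diam σ ≤ r and σ has a vertex w ∈ V_k^{a−1}, then |θ_k^{a−1}σ| ⊂ B_r(w), a set of diameter at most 3r. Therefore F^a = F′ + I, and

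**(5)** F^a/I ≅ F′/(F′ ∩ I).

*Step 2: an equivariant substitute for e.* We construct Q-equivariant augmented chain maps

f_k: C_*(U_k;𝔽_p) → C_*(V_k^a;𝔽_p)

that vanish above degree nq and are controlled uniformly in k. Fix k and write C = C_*(V_k^a;𝔽_p).

Put e′ = θ_k^a e: C → C. This is an augmented chain map that vanishes above degree n. It has the same control as e, because for a simplex σ on V_k^a the set B_ρ(|σ|) is invariant under g_k^q. The conjugates e^{(j)} = g_k^j e′ g_k^{−j}, for j ∈ ℤ/q, have the same properties.

Let the generator of Q act on C^{⊗q} by

T(b₀ ⊗ … ⊗ b_{q−1}) = ± g_kb_{q−1} ⊗ g_kb₀ ⊗ … ⊗ g_kb_{q−2},

with the Koszul sign. We compose three equivariant augmented chain maps.

* For a simplex σ on U_k, let C(σ) ⊂ C be spanned by all simplices whose vertices are vertices of σ. Then σ ↦ C(σ)^{⊗q} is an equivariant acyclic carrier. Since Q acts freely on the simplices of U_k, induction over orbit representatives gives an equivariant augmented chain map Δ: C_*(U_k;𝔽_p) → C^{⊗q} with Δσ ∈ C(σ)^{⊗q}.
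* The map e^{(0)} ⊗ … ⊗ e^{(q−1)} commutes with T, since e^{(j+1)}g_k = g_ke^{(j)}. It vanishes above degree nq.
* Let μ: C^{⊗q} → C be the Eilenberg–Zilber shuffle map into C_*((V_k^a)^q;𝔽_p), followed by the map induced by (w₀,…,w_{q−1}) ↦ w₀ ∪ … ∪ w_{q−1}. The shuffle map is natural and commutes with signed permutations of the factors, and union is symmetric. Hence μT = g_kμ.

Set f_k = μ(e^{(0)} ⊗ … ⊗ e^{(q−1)})Δ. Each vertex of f_kσ is a union of vertices of chains e^{(j)}τ, where τ is a simplex of C(σ) with dim τ ≤ dim σ. So the control of f_k is independent of k.

*Step 3: conclusion.* The formula of Lemma 2.1 gives equivariant, uniformly controlled homotopies between the inclusions C_*(U_k;𝔽_p) → C_*(V_k^a;𝔽_p) and the maps f_k. They define an equivariant map h′: F′ → F^a with z = ∂h′z + h′∂z in degrees greater than nq.

By (2), h′ sends F′ ∩ I into I. By (5), it induces an equivariant map on F^a/I satisfying the same identity. The identity passes to coinvariants, and (4) finishes the proof. ∎

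### 4.4. Smith induction

Put F̄^a = F^a/(g−1)F^a.

**Lemma 4.4.** *For every a ≥ 0, H_n(F^a) = 0 and H_n(F̄^a) = 0.*

*Proof.* The case a = 0 is Lemma 4.2, since F̄⁰ = F⁰. Let a ≥ 1, assume the result for a−1, and keep the notation Q and D. Lemma 4.2 and the long exact sequence show that H_i(D) = 0 for i > n, and that H_n(F^a) → H_n(D) is injective.

Thus … → D_{n+1} → D_n is a free resolution of M = D_n/∂D_{n+1}. By Lemma 4.3, H_j(Q;M) = 0 for all large j. Tate cohomology of a cyclic group has period two, so it vanishes on M in all degrees. In particular, the norm ν = 1 + g + … + g^{q−1} induces an isomorphism M_Q → M^Q.

The same is true for the free module D_{n−1}. Taking kernels of ∂ gives an isomorphism

**(6)** ν: H_n(D_Q) → H_n(D)^Q.

The norm kills F^{a−1}, because g^{q/p} acts trivially there and the characteristic is p. So ν defines a chain map D_Q → F^a, and (6) factors as

H_n(D_Q) → H_n(F^a)^Q ↪ H_n(D)^Q.

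Both arrows are therefore isomorphisms.

By (1), φν = qφ = 0. Hence φ vanishes on H_n(F^a)^Q. But φ is injective there, by Lemma 4.2. So H_n(F^a)^Q = 0 and H_n(D_Q) = 0.

Every nonzero 𝔽_pQ-module has a nonzero invariant vector, since (g−1)^q = 0. Thus H_n(F^a) = 0. Finally, F^{a−1} is degreewise an equivariant summand of F^a, so

0 → F̄^{a−1} → F̄^a → D_Q → 0

is exact. This gives H_n(F̄^a) = 0. ∎

### 4.5. The contradiction

A function on a finite g_k-orbit has sum zero exactly when it lies in the image of g_k − 1. Summation over orbits therefore identifies 𝒞(R)/(g−1)𝒞(R) with the sequences of R-valued functions on g_k-orbits of simplices, of common scale, modulo sequences that are eventually zero.

Let F̄^a(R) be the subcomplex supported on orbits of length dividing p^a. Then F̄^a(𝔽_p) = F̄^a, and F̄^a(−) takes short exact sequences of coefficient groups to short exact sequences of complexes. Lemma 4.4 and induction on m give

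**(7)** H_n(F̄^a(ℤ/p^m)) = 0 for all a ≥ 0 and m ≥ 1.

Choose m with φ(c) ≢ 0 mod p^m. Let c̄ be the image of the constant sequence (c,c,…) in 𝒞(ℤ/p^m)/(g−1)𝒞(ℤ/p^m). It is a cycle.

Since c is g_k-invariant, the coefficient of c̄ on the g_k-orbit O of σ is #O · c(σ). Orbit lengths are powers of p, so this coefficient is zero whenever #O ≥ p^m. Hence c̄ lies in F̄^m(ℤ/p^m), and by (7) it is a boundary.

By (1), φ descends to the quotient complex, where it still kills boundaries. Thus φ(c) ≡ 0 mod p^m. This contradiction proves Theorem 4.1. ∎

## 5. Proofs of the main results

### 5.1. Theorem 2.2

Let d bound the vertex degrees of X. Choose L that works in Theorem 4.1 for all primes p ≤ d. Let U be the pointwise stabilizer of B_L(x₀) in the group K of Proposition 3.2. Its image Ū in Aut(X) is profinite.

Let g ∈ Ū. The closure of ⟨g⟩ is procyclic, so g is the product of its p-parts g_p ∈ Ū. All orbits of g_p have p-power length.

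If p > d, then g_p fixes all neighbours of any vertex it fixes, so g_p = 1. If p ≤ d, then g_p moves every point by at most L. Hence g moves every point by at most dL.

It follows that the U-orbits in X have bounded cardinality. The same holds for H = G_{x₀}, in which U has finite index. So the indices

[H : H ∩ γHγ⁻¹] = #(Hγx₀), γ ∈ G,

are bounded.

By the theorem of Schlichting and Bergman–Lenstra [Sc, BL], a subgroup with this property is commensurable with a normal subgroup N of G. The closure of N ∩ H has finite index in H, so it is compact and open. The closure of N is a finite union of its cosets, and is therefore a compact open normal subgroup of G. ∎

### 5.2. Theorem A

**Lemma 5.1.** *If a compactly generated tdlc group G has a uniform lattice Γ with cd_ℚ Γ ≤ m, then cd_ℚ G ≤ m.*

*Proof.* Let G act geometrically on X. Since Γ acts with finite stabilizers, there is a Γ-equivariant augmented chain map E₀ of C_*(X;ℚ) that vanishes above degree m. Using the invariant probability measure on G/Γ, put

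Eσ = ∫_{G/Γ} gE₀g⁻¹σ d(gΓ).

The integrand is locally constant on a compact space, so it takes finitely many values. Thus E is a G-equivariant augmented chain map into C_*(X;ℝ), vanishing above degree m. Apply a ℚ-linear retraction ℝ → ℚ to its coefficients to obtain (E_m). ∎

*Proof of Theorem A.* (1) The complex C_*(Γ) is a free ℤΓ-resolution of ℤ. Factoring through a projective resolution of length n gives an equivariant, hence controlled, map e as in (P1).

Taking the coefficient of 1 ∈ Γ identifies Hom_Γ(C_*(Γ),ℤΓ) with CX^*(Γ). So HXⁿ(Γ) = Hⁿ(Γ;ℤΓ), and (P2) holds. Both conditions are quasi-isometry invariants, so Theorem 2.2 applies to a Cayley–Abels graph of G.

(2) Let Γ be a lattice in a tdlc group G. Since Γ is torsion-free, a compact open subgroup acts freely on G/Γ. Its orbits all have the same positive measure, so there are finitely many. Hence Γ is uniform, and G is compactly generated and quasi-isometric to Γ. Apply Lemma 5.1 and part (1).

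A proper cocompact action of Γ on a connected locally finite graph makes Γ a uniform lattice in the automorphism group. So Γ is graphically discrete.

(3) Let N be a compact open normal subgroup of the automorphism group of a Cayley graph. The N-orbits partition Γ into finite sets, which are permuted by left multiplication. The orbit of 1 is therefore a finite subgroup of Γ, hence trivial. So N is trivial, and the automorphism group is discrete. Its vertex stabilizers are then finite, so Γ has finite index. ∎

### 5.3. Theorem B

A hyperbolic graph of bounded degree has contractible, finite-dimensional Rips complexes for all large parameters [BH, III.Γ.3]. Let Y be such a complex for Γ. By Bestvina and Mess [BM],

H_c^i(Y) ≅ H^i(Γ;ℤΓ) ≅ Ȟ^{i−1}(∂Γ;ℤ),

where the last group is reduced. This gives (P2), and shows that H_c^i(Y) = 0 for i > n.

To prove (P1), we first work with the simplicial chain complex of Y. Suppose e is a controlled augmented chain self-map of this complex that vanishes above a degree m > n. For each oriented m-simplex σ, the cocycle δ_σe is supported within a uniformly bounded distance of σ. As H_c^m(Y) = 0, it equals η_σ∂ for a finitely supported cochain η_σ.

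We can choose η_σ supported within a uniformly bounded distance of σ. Indeed, the cocycles supported in a given ball form a finitely generated group, and there are finitely many Γ-orbits of balls of each radius.

Define uτ = Σ_σ η_σ(τ)σ, using one orientation of each σ. Then u is controlled, and e − u∂ − ∂u vanishes above degree m−1. Starting with the identity and descending from dim Y, we obtain such a map vanishing above degree n.

Precompose it with an equivariant augmented chain map from C_*(Γ) to the simplicial chains of Y, which exists because Y is contractible. Postcompose with the chain map back to C_*(Γ) given by a total order on Γ. Both maps are controlled, so this proves (P1).

Now let G be quasi-isometric to Γ. Its Cayley–Abels graph is a hyperbolic coarse n-pseudomanifold. The rational chains on the barycentric subdivision of a contractible Rips complex of this graph form a projective resolution of ℚ of finite length. Hence cd_ℚ G < ∞, and Theorem 2.2 applies. ∎

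### 5.4. Corollary C

For n = 2 the manifold is a hyperbolic surface, so assume n ≥ 3. The group Γ = π₁M is torsion-free and hyperbolic, with boundary Sⁿ⁻¹.

By [BFS, Theorem A], whose hypotheses are verified there for such groups, a nontrivial lattice embedding of Γ is virtually isomorphic to an embedding Γ′ < G′ of one of three kinds:

1. an irreducible lattice in a connected centre-free semisimple Lie group without compact factors;
2. an irreducible S-arithmetic lattice with both real and non-Archimedean factors, up to tree extension;
3. a uniform lattice in a non-discrete tdlc group with trivial amenable radical.

The group Γ′ is also hyperbolic with boundary Sⁿ⁻¹. Theorem B excludes case 3. Non-elementary hyperbolic groups have infinite normal subgroups of infinite index. So Margulis's normal subgroup theorem excludes case 2, and excludes higher rank in case 1. A non-uniform rank one lattice contains ℤ² or is virtually free. Hence Γ′ is a uniform lattice acting on a rank one symmetric space S of dimension n.

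Thus Γ has a normal subgroup of finite index that is isomorphic to a uniform lattice in Isom(S). By Mostow rigidity, its action on S extends to Γ. The extended action is proper and cocompact, and it is free because Γ is torsion-free. So M is homotopy equivalent to Γ\S.

The two manifolds are homeomorphic by geometrization if n = 3. For n ≥ 5 they are homeomorphic by the Farrell–Jones topological rigidity theorem for closed nonpositively curved manifolds [FJ]. ∎

## 6. All ranks occur: a question of Serre

In 1974 Serre asked whether, for a finitely presented group Γ and a field 𝔽, every Γ-invariant subspace of Hⁿ(Γ;𝔽Γ) has dimension 0, 1 or ∞. Farrell and Margolis proved positive results in the lowest nonvanishing degree. The general question is listed as open in [M, Question 1.2].

The following examples answer it negatively and satisfy the hypotheses of Theorem A. The computation can also be read off from Davis's formula for Coxeter groups [D].

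**Proposition 6.1.** *For each s ≥ 1 there is a finite aspherical 3-complex whose fundamental group Γ satisfies H³(Γ;RΓ) ≅ R^s for every commutative ring R.*

*Proof.* Choose a prime ℓ > 3^s, and put A = {±(1,0), ±(0,1), ±(1,1)}. For 0 ≤ j < s, the Cayley graph of (ℤ/ℓ)² with generating set 3^jA is the 1-skeleton of a flag triangulation T_j of the torus. These tori have the same vertices and no common edges.

A triangle in the union of the graphs gives a relation 3^i a + 3^j b + 3^k c ≡ 0 mod ℓ, with a,b,c ∈ A and i ≤ j ≤ k. Since ℓ > 3^s, the relation holds in ℤ². Comparing sup norms gives j = k. Divisibility by 3 then gives i = j. Hence J = ⋃T_j is a 2-dimensional flag complex.

Let Σ be the Davis complex of the right-angled Coxeter group with nerve J. It is a CAT(0) cube complex in which every vertex link is J. The commutator subgroup Γ acts freely and cocompactly on Σ, so H³(Γ;RΓ) = H_c³(Σ;R).

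Say that a 3-cube has type j if its link triangles lie in T_j. Every square lies in exactly two 3-cubes, and these have the same type. The type j cubes at a vertex are connected through squares, and every edge of Σ lies in a cube of type j. So all cubes of type j are connected through squares.

These cubes can be oriented coherently: at the vertex w, use a fixed orientation of T_j multiplied by (−1)^{length(w)}. Therefore the cokernel of C_c²(Σ;R) → C_c³(Σ;R) is a direct sum of one copy of R for each type. ∎

**What remains open.** We do not know whether the hypothesis cd_ℚ G < ∞ can be removed from Theorem 2.2, although it is automatic for the lattice envelopes and hyperbolic groups considered here. Apart from Corollary C, we have not treated lattice envelopes with a nontrivial identity component.
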